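\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\dl}{\operatorname{dl}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\wt}{\widetilde}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
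\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\newtheorem{corl}[thml]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Character heights and derived length]{The number of character heights bounds the derived length of a defect group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The It\^o--Michler theorem and Brauer's height zero conjecture describe what happens when the $p$-part of the character degree is constant on a finite group or on a $p$-block. We treat an arbitrary number of $p$-parts. If the irreducible characters in a block have $n$ distinct heights, we prove that its defect groups have derived length at most $\kappa n^2$, where $\kappa$ is an absolute constant. The existence of such a bound was conjectured by Moret\'o in 2003. It rests on a corresponding extension of the Gluck--Wolf--Navarro--Tiep theorem on characters over a normal subgroup.
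\end{abstract}

\maketitle

\section{Introduction}

By the It\^o--Michler theorem, the irreducible characters of a finite group $G$ all have degree prime to $p$ exactly when $G$ has a normal abelian Sylow $p$-subgroup. Each half of this conclusion is now understood in terms of blocks. Commutativity is governed by Brauer's height zero conjecture, whose proof was completed in \cite{mnst}. Normality is detected by the principal blocks for the other primes, as shown by Moret\'o and Schaeffer Fry \cite{ms}. In all these results the $p$-part of the degree takes a single value on the relevant set of characters. It is natural to ask what survives when it takes $n$ values.

For $p$-groups, Taketa's theorem says that the derived length is at most $n$. In 2003, Moret\'o conjectured that the derived length of a Sylow $p$-subgroup of any finite group is bounded in terms of the number of $p$-parts of its character degrees. More generally, he conjectured that the derived length of a defect group of a block $B$ is bounded in terms of the size of the set $\hgt(B)$ of heights of the characters in $\Irr(B)$. (See \cite{mor04}, and Conjectures 4.2(3) and 4.5(3) of the recent survey \cite{mor26}.) Our main result proves this for all blocks of all finite groups.

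\begin{thml}\label{A}
There is an absolute constant $\kappa$ such that, for every prime $p$ and every $p$-block $B$ of a finite group with defect group $D$,
\[
\dl(D)\le \kappa\,|\hgt(B)|^2 .
\]
\end{thml}

The principal block gives the following extension of the abelian half of the It\^o--Michler theorem.

\begin{corl}\label{B}
Let $P$ be a Sylow $p$-subgroup of a finite group $G$. If the irreducible character degrees of $G$ have $n$ distinct $p$-parts, then $\dl(P)\le\kappa n^2$.
\end{corl}

These conjectures had been verified for symmetric and general linear groups \cite{mor04,gms}, and groups with only one degree divisible by $p$ were treated in \cite{imnt}. Much more is known about the \emph{largest} $p$-part of a degree, by work of Moret\'o and Wolf \cite{mw} and of Yang and Qian \cite{yq}. That invariant can be arbitrarily large even when $n=2$. Theorem \ref{A} also bounds $\dl(D)$ in terms of the number of character degrees in $B$, which is a qualitative form of a question of Navarro studied in \cite{gms}.

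A central step towards the height zero conjecture was the theorem of Gluck and Wolf \cite{gw}, extended to all finite groups by Navarro and Tiep \cite{nt}. It says that $G/N$ has abelian Sylow $p$-subgroups if $\chi(1)/\theta(1)$ is prime to $p$ for every $\chi\in\Irr(G)$ over a given $\theta\in\Irr(N)$. The next result plays the same role here.

\begin{thml}\label{C}
Let $N\trianglelefteq G$ and $\theta\in\Irr(N)$. Suppose that the integers $\chi(1)/\theta(1)$, for $\chi\in\Irr(G)$ over $\theta$, have $n$ distinct $p$-parts, and that one of these integers is prime to $p$. Then the Sylow $p$-subgroups of $G/N$ have derived length at most $\kappa n^2$.
\end{thml}

The last hypothesis cannot be dropped, since $p$-groups of central type have unbounded derived length. Our proofs use the classification of finite simple groups, but not \cite{mnst} or \cite{nt}. We do not optimize $\kappa$, so the case $n=1$ does not recover those theorems. Nor do we obtain the logarithmic bound that Moret\'o expects, which is open even for $p$-groups.

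In Section 2, we find many heights in the blocks of quasisimple groups. In Section 3, we transfer these heights from a component to the whole group. Section 4 contains the inductive mechanism for Theorem \ref{C} and its application to permutation actions. We treat primitive linear groups and prove Theorems \ref{A} and \ref{C} in Section 5. In Section 6, we return to the normal half of the It\^o--Michler theorem.

\section{Quasisimple groups}

All groups, other than algebraic groups, are finite, and our notation follows \cite{isa,nav}. We fix a prime $p$ and let $v$ be the $p$-adic valuation. We write $\dl_p(X)$ for the derived length of a Sylow $p$-subgroup of $X$. The constants $c,c_0,c_1,\dots$ are absolute; in particular, they do not depend on $p$. The value of $c$ may change from line to line. We use freely that $\dl_p(\Sym(w))=\lfloor\log_pw\rfloor$, that quasisimple groups are $2$-generated, and that their outer automorphism groups have derived length at most $3$.

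For a partition $\nu$, let $\eta(\nu)$ be the sum of $v(h)$ over the hook lengths $h$ of $\nu$.

\begin{lem}\label{part}
The function $\eta$ takes at least $\lfloor\log_pw\rfloor-1$ values on the partitions of $w\ge1$.
\end{lem}

\begin{proof}
Let $w=\sum_{i=0}^ka_ip^i$ be the $p$-adic expansion, with $a_k\neq0$. Row $i$ of the $p$-core tower of $\nu$ is an arbitrary sequence of $p^i$ $p$-cores, of total size $\alpha_i$ say, subject to $\sum\alpha_ip^i=w$. Macdonald's formula (see \cite[Sec.~6]{ols93}) gives $\eta(\nu)=(w-\sum\alpha_i)/(p-1)$.

We may take $\alpha_i=a_i$ for all $i$. For $2\le j<k$, we may also decrease $\alpha_k$ by $1$, increase $\alpha_j$ by $p$, and increase $\alpha_i$ by $p-1$ for $j<i<k$. The altered rows can be filled with single boxes, since $2p-1\le p^2$. This lowers $\eta$ by $k-j$.
\end{proof}

Let $X$ be a group with $\bZ(X)$ of order prime to $p$, and let $O\le\Aut(X)$ be a $p$-group. Then $O\cap\Inn(X)$ is the isomorphic image, under $u\mapsto\operatorname{inn}(u)$, of a unique $p$-subgroup $X_O$ of $X$. The elements $u^{-1}\operatorname{inn}(u)$ with $u\in X_O$ form a normal subgroup of $X\rtimes O$. We write $X*O$ for the quotient. It contains $X$ as a normal subgroup with factor group $O/(O\cap\Inn(X))$. If this factor group is cyclic, then every $O$-invariant irreducible character of $X$ extends to $X*O$.

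\begin{thm}\label{qs}
There is a constant $c_0$ with the following property. Let $L$ be quasisimple with $p\nmid|\bZ(L)|$, and let $b$ be a block of $L$ with defect group $D$. Let $O$ be a Sylow $p$-subgroup of the stabilizer of $b$ in $\Aut(L)$. Then $\Irr(b)$ contains at least $\frac12\dl(D)-c_0$ characters of distinct heights, each of which extends to $L*O_1$ for some subgroup $O\cap\Inn(L)\le O_1\le O$ with $|O:O_1|\le c_0$.
\end{thm}

\begin{proof}
Suppose that $L/\bZ(L)$ is of Lie type. A Sylow $p$-subgroup has class less than the Coxeter number in the defining characteristic, and otherwise it comes from the normalizer of a maximal torus. So $\dl(D)$ is bounded if the algebraic group has rank at most $8$. We may discard these groups, the sporadic and Tits groups, and the alternating groups of degree at most $7$.

Suppose that $L/\bZ(L)=\Alt(m)$ with $m\ge8$. Take a block of $\Sym(m)$, or of a double cover, that covers $b$. Let $w$ be its weight, which we may assume to be positive. Then $D$ embeds in $\Sym(pw)$. For $\nu\vdash w$, this block contains a character whose $p$-quotient (or $p$-bar quotient) has $\nu$ as an ordinary component and is otherwise empty. By the hook and bar formulas \cite{ols93}, the valuation of its degree is a constant minus $\eta(\nu)$. Passing to a constituent in $b$ changes the valuation by at most $1$. Since $|\Out(L)|=2$, Lemma \ref{part} gives the result.

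We may now write $L=G/Z_1$, where $G=\mathbf G^F$ for a simple, simply connected classical group $\mathbf G$ of rank $\ell>8$. We view $b$ also as a block of $G$, and $O$ as a subgroup of $\Aut(G)$. Let $G\le\wt G$ come from a regular embedding to which the graph and field automorphisms extend. In type $A$, we take $\wt G$ to be the general linear or unitary group. Every $a\in O$ extends to an automorphism $\wt a$ of $\wt G$, a product of an inner and a graph-field automorphism. Restriction from $\wt G$ to $G$ is multiplicity free \cite[Thm.~15.11]{ce04}.

For semisimple $s\in\wt G^*$, the Jordan decomposition labels the Lusztig series $\cE(\wt G,s)$ by tuples $(\psi_i)$ of unipotent characters of the $F$-simple factors $C_i$ of $\bC_{\wt G^*}(s)$. The degree is a fixed multiple of $\prod_i\psi_i(1)$. The $C_i$ are classical, and at most two of them are not of type $A$.

If $C_i$ is defined over $\FF_q$, then for each $\mu\vdash m$ it has a unipotent character of degree
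\begin{equation}\label{deg}
\frac{\gamma\,q^{a(\mu)}}{\prod|(\epsilon q)^h-1|}\qquad\text{or}\qquad\frac{\gamma\,q^{a(\mu)}}{\prod(q^h-1)(1+q^{r+\delta})}.
\end{equation}
The first expression is for type $A^\epsilon_{m-1}$. The second is for the principal series character labelled by $(\mu,\emptyset)$ in types $D_m$, $B_m$ or $C_m$, and ${}^2D_{m+1}$, with $\delta=0,1,2$ respectively (see \cite[Sec.~10.5]{gp} and \cite{cj}). Here $\gamma$ is independent of $\mu$, and $a(\mu)=\sum_j(j-1)\mu_j$. The products run over the boxes of $\mu$, with hook length $h$ and content $r$.

\medskip
\emph{Step 1: There are a semisimple $p'$-element $s$ and a subset $\cU\subseteq\cE(\wt G,s)$, labelled by a product $\prod_i\cU_i$, such that}
\begin{enumerate}
\item[(a)] \emph{each $\chi\in\cU$ lies over a character in $b$ or over the Steinberg character;}
\item[(b)] \emph{for each $a\in O$, we have $\cU^{\wt a}=\cU\zeta$ for some $\zeta\in\Irr(\wt G/G)$ of $p'$-order;}
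\item[(c)] \emph{$v(\psi(1))$ takes at least $\dl(D)-c$ values for $\psi\in\cU_1$.}
\end{enumerate}
\medskip

Suppose first that $p$ is not the defining characteristic. Let $\wt b$ be a block of $\wt G$ covering $b$, lying in $\cE_p(\wt G,s)$ for a $p'$-element $s$. Put $\cU=\Irr(\wt b)\cap\cE(\wt G,s)$. Then (a) holds. So does (b), because $\Irr(\wt G/G)$ is transitive on the blocks covering $b$, and its Sylow $p$-subgroup fixes them.

For odd $p$, we use the classification of blocks in \cite{fs82,fs89,ce99}. The set $\cU$ consists of the tuples in which each $\psi_i$ has a prescribed core or cocore, and hence a prescribed weight $w_i$. A defect group of $\wt b$ is an extension of an abelian group by a subgroup of $\prod_i\Sym(w_i)$. Number the factors so that $w_1$ is largest. For $\nu\vdash w_1$, choose a character in $\cU_1$ with quotient $(\nu,\emptyset,\dots,\emptyset)$. By the hook formula for partitions and symbols \cite{ols86}, the valuation of its degree is a constant minus $\eta(\nu)$. Now (c) follows from Lemma \ref{part}.

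For $p=2$, the set $\cE_2(\wt G,s)$ is a single block. Its defect groups are the Sylow $2$-subgroups of a Levi subgroup dual to $\bC_{\wt G^*}(s)$ (see \cite[Prop.~1.5]{eng}). Thus $\cU=\cE(\wt G,s)$ and $\dl(D)\le\log_2m+c$, where $m$ is the largest parameter in \eqref{deg}, attained for $C_1$ say. For $\nu\vdash\lfloor m/2\rfloor$, let $\mu\vdash m$ have $2$-quotient $(\nu,\emptyset)$. The even hook lengths of $\mu$ are twice the hook lengths of $\nu$. The number of odd hook lengths and the number of odd contents do not depend on $\nu$. Hence the valuation of \eqref{deg} is a constant minus $\eta(\nu)$, and again (c) follows.

Now let $p$ be the defining characteristic. We may assume that $D\ne1$. Then $\Irr(b)$ consists of all the characters over some $\lambda\in\Irr(\bZ(G))$, apart from the Steinberg character \cite{hum}. Let $\mathbf M$ be the standard Levi subgroup with simple roots $\alpha_2,\dots,\alpha_{\ell-1}$ in type $A$, and $\alpha_2,\dots,\alpha_{\ell-2}$ otherwise, in Bourbaki's numbering. The fundamental weights of the omitted nodes are trivial on $[\mathbf M,\mathbf M]$, and they separate the elements of $\bZ(\mathbf G)$. Hence $\lambda$ extends to the abelian $p'$-group $\mathbf M^F/[\mathbf M,\mathbf M]^F$.

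The group $O$ acts on the set of these extensions through $\Out(G)$, so it fixes one of them, say $\tau$. Then $O$ stabilizes the rational Lusztig series containing the constituents of $R_{\mathbf M}^{\mathbf G}(\tau)$. Let $\cU=\cE(\wt G,s)$ be a series over it. Then (a) and (b) hold. Since $s$ centralizes a Levi subgroup dual to $\mathbf M$, some factor $C_1$ has parameter $m\ge\ell-4$. By \eqref{deg}, the partitions $(m-j,j)$ with $2\le j\le m/2$ give distinct valuations. As $\dl(D)\le\log_2\ell+c$, we obtain (c).

\medskip
\emph{Step 2: Construction of the characters.}
\medskip

Call $i$ and $j$ equivalent if some isomorphism of the corresponding adjoint groups of Lie type carries $\cU_i$ onto $\cU_j$. In every equivalence class not containing $1$, fix an index $i$ and a member of $\cU_i$. In the class of $1$, choose a variable $\psi\in\cU_1$. Let $\Theta_\psi\subseteq\cU$ consist of the tuples whose entries are images of the chosen characters under such isomorphisms.

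Automorphisms fix the unipotent characters in type $A$, and have orbits of length at most $3$ on them in the other classical types \cite[Thm.~2.5]{mal}. So $|\Theta_\psi|\le9$, and $|\Theta_\psi|=1$ if $\mathbf G$ has type $A$. The members of $\Theta_\psi$ have a common degree, whose valuation is a strictly increasing function of $v(\psi(1))$.

The Jordan decomposition for $\wt G$ is compatible with automorphisms and with multiplication by $\Irr(\wt G/G)$ \cite[Thm.~3.1]{cs}. Therefore, with $a$ and $\zeta$ as in (b), the map $\chi\mapsto\chi^{\wt a}\zeta^{-1}$ preserves $\Theta_\psi$. It follows that $O$ stabilizes the set $X_\psi$ of characters in $b$ that lie under $\Theta_\psi$. By (a), this set is non-empty for all but at most one $\psi$.

Let $\chi\in\Theta_\psi$. Since $s$ is a $p'$-element, $\chi$ is trivial on $\bZ(\wt G)_p$, and its stabilizer in $\Irr(\wt G/G)$ is a $p'$-group. So the number of constituents of $\chi_G$ is prime to $p$. Thus the members of $X_\psi$ are characters of $L$ whose degrees have valuation $v(\chi(1))$. By (c), it suffices to find some $\theta\in X_\psi$ with the extension property.

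In types $B$, $C$ and $D$, we have $|X_\psi|\le36$, and $\Out(L)$ has a cyclic subgroup of index at most $8$. So any $\theta\in X_\psi$ will do.

In type $A$, write $\Theta_\psi=\{\chi\}$. The set $X_\psi$ is an orbit of a subgroup of the abelian group $\wt G/G$ on the constituents of $\chi_G$. So it has $p'$-size, and $O$ fixes some $\theta\in X_\psi$. Let $G_1/G$ be the Sylow $p$-subgroup of $\wt G/G$. Then $\theta$ is $G_1$-invariant, and $\chi_{G_1}$ has a unique constituent $\theta_1$ over $\theta$, which extends $\theta$. Since $\chi^{\wt a}=\chi\zeta$ and $\zeta$ is trivial on $G_1$, the character $\theta_1$ is $O$-invariant.

We view $\theta_1$ as a character of $L_1=G_1/Z_1\bZ(\wt G)_p$. This group contains $L$, has center of $p'$-order, and induces all the inner-diagonal automorphisms of $p$-power order. Choose $O_1$ of index at most $2$ in $O$, containing $O\cap\Inn(L_1)$ and cyclic modulo this subgroup. Then $\theta_1$ extends to $L_1*O_1$. Composing with the natural map $L*O_1\to L_1*O_1$ gives an extension of $\theta$.
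\end{proof}

\section{Blocks and components}

We need to compare heights in a group and in a normal subgroup. If $\chi\in\Irr(G)$ lies over $\theta\in\Irr(N)$, where $N\trianglelefteq G$, then
\begin{equation}\label{murai}
\hgt(\chi)\ge\hgt(\theta)
\end{equation}
by \cite[Lem.~2.2]{mur}. The bound in the other direction below is a variant of results of Murai \cite{mur}. Its proof uses the graded algebra introduced by Dade \cite{dad}.

\begin{lem}\label{up}
Let $B$ be a block of $G$ with defect group $D$, covering a $G$-invariant block $b$ of $N\trianglelefteq G$. Let $D\cap N\le Q\le D$, and suppose that $\theta\in\Irr(b)$ extends to $QN$. Then some $\chi\in\Irr(B)$ over $\theta$ satisfies $\hgt(\chi)\le\hgt(\theta)+v(|D:Q|)$.
\end{lem}

\begin{proof}
Let $\cO$ be a sufficiently large $p$-adic valuation ring with residue field $k$. Write the block idempotent of $B$ as $e_B=\sum_{x\in G/N}e_x$, where $e_x\in\cO Ge_b$ is supported on the coset $x$. The reductions $\bar e_x$ lie in the $G/N$-graded algebra $\mathcal A=\bC_{kGe_b}(N)$. Its identity component is the local ring $\bZ(kNe_b)$.

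Let $u$ be the sum of those $\bar e_x$ for which $x$ centralizes $DN/N$. Then $\Br_D(u)=\Br_D(e_B)$ is a nonzero idempotent, so $u$ is not nilpotent. On the other hand, a product of $m|G:N|$ homogeneous non-units of $\mathcal A$ contains $m$ consecutive segments lying in the identity component, and hence in its radical. Such a product is zero for large $m$. So $e_x$ is a unit of $\cO Ge_b$ for some $x$ centralizing $DN/N$.

Since $e_x$ centralizes $N$, the elements of $x$ act on $\cO Ne_b$ as inner automorphisms, and so they fix $\theta$. Since $e_B$ is supported on $p$-regular elements, $x$ is $p$-regular. Let $H/N=QN/N\times\langle x\rangle$. By \cite[Cors.~11.22 and 11.31]{isa}, $\theta$ has an extension $\psi$ to $H$. Let $\xi$ be the class function of $H$ that equals $\psi$ on the coset $xQN$ and is $0$ elsewhere. As $H/QN$ is a cyclic $p'$-group, $\xi$ is an $\cO$-linear combination of extensions of $\theta$. The $p$-regular elements of $xQN$ lie in $x$, so
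\[
\sum_{\chi\in\Irr(B)}[\xi^G,\chi]\chi(1)=\xi^G(e_B)=|G:H|\,\psi(e_x).
\]
Now $e_x$ is a central unit of $\cO He_b$, so $\psi(e_x)/\theta(1)$ is a unit of $\cO$. Hence some $\chi\in\Irr(B)$ over $\theta$ has $v(\chi(1))\le v(|G:QN|\theta(1))$. This is the claim, since $D\cap N$ is a defect group of $b$.
\end{proof}

\begin{thm}\label{comp}
There is a constant $c_1\ge1$ with the following property. Let $B$ be a block of $G$ with $|\hgt(B)|\le n$, and let $L$ be a component of $G$. If a block of $L$ contains a constituent of $\chi_L$ for some $\chi\in\Irr(B)$, then its defect groups have derived length at most $c_1n$.
\end{thm}

\begin{proof}
By the Fong--Reynolds theorem \cite[Thm.~9.14]{nav}, we may assume that $B$ covers a $G$-invariant block of $\bE(G)$. Let $N=L_1\cdots L_t$ be the product of the conjugates of $L$. Let $b$ be the block of $N$ covered by $B$, and let $b_i$ be the block of $L_i$ covered by $b$. We replace $B$ by a block of $G/\bO_p(\bZ(N))$ that it dominates. This lowers the derived length in question by at most $1$, and does not increase the number of heights. So we may assume that $p\nmid|\bZ(N)|$.

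Let $D$ be a defect group of $B$. Then $D\cap N=D_1\times\dots\times D_t$, where $D_i$ is a defect group of $b_i$. Let $D_0=\bigcap_i\bN_D(L_i)$, so that $v(|D:D_0|)\le v(t!)\le t$. The pairs $(L_i,b_i)$ are conjugate in $G$.

Let $h$ be one of the heights provided by Theorem \ref{qs}. For each $i$, apply that theorem with a Sylow subgroup containing the image of $D_0$ in $\Aut(L_i)$. We obtain characters $\theta_i\in\Irr(b_i)$ of height $h$ and a subgroup $D\cap N\le Q\le D_0$ of index at most $c_0^t$, such that $\theta_i$ extends to $L_i*O_i$. Here $O_i$ is the image of $Q$ in $\Aut(L_i)$.

The tensor product of these extensions is a representation of $(L_1\times\dots\times L_t)\rtimes Q$. We claim that it factors through $NQ$. An element in the kernel of the map onto $NQ$ has the form $(l_1,\dots,l_t)u$, where $u=d_1\cdots d_t$ with $d_i\in D_i$, and the elements $z_i=l_id_i$ are central with product $1$ in $N$. Its image in $L_i*O_i$ is $z_i$. It therefore acts as the value at $z_1\cdots z_t=1$ of the linear character of $\bZ(N)$ under $b$. This proves the claim.

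Thus the product $\theta\in\Irr(b)$ of the $\theta_i$, which has height $th$, extends to $NQ$. By \eqref{murai} and Lemma \ref{up}, $B$ has a height in the interval $[th,\,t(h+c)]$. A given height of $B$ lies in at most $c+1$ of these intervals. Hence $\frac12\dl(D_1)-c_0\le(c+1)n$.
\end{proof}

\section{Relative degrees and permutation actions}

For $N\trianglelefteq G$ and $\theta\in\Irr(N)$, put
\[
\cH(G|\theta)=\{v(\chi(1)/\theta(1)) : \chi\in\Irr(G|\theta)\}.
\]
We call $(G,N,\theta)$ \emph{admissible} if $0\in\cH(G|\theta)$. Let $f(n)$ be the supremum of $\dl_p(G/N)$ over the admissible triples with $|\cH(G|\theta)|\le n$, and put $f(0)=0$. Theorem \ref{C} says that $f(n)\le\kappa n^2$. For the induction, we write
\[
F_n=\max\{f(a)+f(b) : 0\le a,b<n,\ a+b\le n\}.
\]

A \emph{central triple} is a triple $(G,Z,\lambda)$ in which $Z$ is a central $p'$-subgroup of $G$. It is admissible, because $(1_P\times\lambda)^G$ has $p'$-degree for a Sylow $p$-subgroup $P$.

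\begin{lem}\label{red}
Let $(G,N,\theta)$ be admissible.
\begin{enumerate}
\item[(a)] If $N\le M\trianglelefteq G$, then there is an admissible triple $(G,M,\varphi)$ with $\cH(G|\varphi)\subseteq\cH(G|\theta)$.
\item[(b)] There is a central triple $(G_1,Z,\lambda)$ with $\cH(G_1|\lambda)=\cH(G|\theta)$ such that $G_1/Z$ is isomorphic to a subgroup of $p'$-index in $G/N$.
\item[(c)] There is a central triple $(G_1,Z,\lambda)$ with $Z=\bO_{p'}(G_1)$ and $\cH(G_1|\lambda)\subseteq\cH(G|\theta)$ such that $G_1$ and $G/N$ have isomorphic Sylow $p$-subgroups.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\chi\in\Irr(G|\theta)$ with $\chi(1)/\theta(1)$ prime to $p$. For (a), take $\varphi$ under $\chi$ and over $\theta$. For (b), note that $|G:G_\theta|$ divides $\chi(1)/\theta(1)$, and so does the order of the cohomology class of $G_\theta/N$ determined by $\theta$. Let $G_1$ be the corresponding central extension of $G_\theta/N$ by a cyclic $p'$-group (see \cite[Ch.~11]{isa}). For (c), apply (b). If $Z<\bO_{p'}(G_1)$, apply (a) with $M=\bO_{p'}(G_1)$ and use induction on $|G:N|$.
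\end{proof}

\emph{For the rest of this section, $(G,Z,\lambda)$ is a central triple, $\cH=\cH(G|\lambda)$, and $|\cH|\le n$.} Part (a) of the next lemma adapts Taketa's argument; compare \cite{ik}.

\begin{lem}\label{layer}
\begin{enumerate}
\item[(a)] If $R$ is a normal $p$-subgroup of $G$, then $\dl(R)\le n$.
\item[(b)] If $S$ is a component of $G/Z$, then $\dl_p(S)\le c_1n$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For a nontrivial normal $p$-subgroup $M$ of $G$, let $a(M)$ be the least value of $v(\chi(1))$ for $\chi\in\Irr(G|\lambda)$ with $M\not\le\ker\chi$. It suffices to show that $a(M)<a(M')$ if $M'\ne1$.

Let $\chi$ attain $a(M')$, and let $P$ be a Sylow $p$-subgroup. Then $\chi_P$ has an irreducible constituent of degree at most $\chi(1)_p$. This constituent is induced from a linear character of some $Q\le P$. By Clifford's theorem it is nontrivial on $M'$, so $M\not\le Q$. The difference
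\[
(1_Q\times\lambda)^G-(1_{QM}\times\lambda)^G
\]
is a character, none of whose constituents has $M$ in its kernel. Its degree is $|G:QMZ|(|QM:Q|-1)$, which has $p$-part $|P:QM|<\chi(1)_p$. Hence $a(M)<a(M')$.

(b) The group $S$ is the image of a component $L$ of $G$. Let $B$ be the block of a character of $p'$-degree over $\lambda$, so that $\Irr(B)\subseteq\Irr(G|\lambda)$. The constituents of this character on $L$ lie in blocks of maximal defect. Now apply Theorem \ref{comp}.
\end{proof}

Let $Z\le N\trianglelefteq G$. We say that a subgroup $U\le G$ is \emph{visible over $N$} if there is $\theta\in\Irr(N|\lambda)$ of $p'$-degree such that $G_\theta$ is a subgroup of $p'$-index in $U$, and $\theta$ extends to $NP$ for a Sylow $p$-subgroup $P$ of $G_\theta$. Inducing this extension shows that $(G_\theta,N,\theta)$ is admissible. By the Clifford correspondence,
\begin{equation}\label{shift}
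v(|G:U|)+\cH(G_\theta|\theta)\subseteq\cH,\qquad\text{and in particular}\qquad v(|G:U|)\in\cH .
\end{equation}

\begin{lem}\label{gain}
Let $U$ be visible over $N$, and let $N\le C\trianglelefteq U$.
\begin{enumerate}
\item[(a)] There is a central triple $(G_1,Z_1,\lambda_1)$ with $v(|G:U|)+\cH(G_1|\lambda_1)\subseteq\cH$ such that $G_1/Z_1$ is isomorphic to a subgroup of $p'$-index in $U/C$.
\item[(b)] Suppose that $p$ divides $|U:C|$, and let $a$ be the number of elements of $\cH$ smaller than $v(|G:C|)$. Then $a\ge1$ and $\dl_p(U/C)\le f(a)+c_1n$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), apply Lemma \ref{red}(a) to $(G_\theta,N,\theta)$ with $M=G_\theta\cap C$, and then apply Lemma \ref{red}(b).

For (b), we may apply Lemma \ref{red}(c) and assume instead that $Z_1=\bO_{p'}(G_1)$, and that $G_1$ and $U/C$ have isomorphic Sylow $p$-subgroups. Let $M/Z_1$ be a minimal normal subgroup of $G_1/Z_1$. Its order is divisible by $p$, and $\dl_p(M)\le c_1n$ by Lemma \ref{layer}. Choose $(G_1,M,\varphi)$ as in Lemma \ref{red}(a). Every element of $\cH(G_1|\varphi)$ is at most $v(|G_1:M|)<v(|U:C|)$. Hence $1\le|\cH(G_1|\varphi)|\le a$, and $\dl_p(G_1/M)\le f(a)$.
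\end{proof}

A $G$-set $\Omega$ is \emph{visible over $N$} if $N$ acts trivially on $\Omega$ and the setwise stabilizer $G_\Sigma$ is visible over $N$ for every $\Sigma\subseteq\Omega$. We have two sources of such sets.

\begin{lem}\label{vis}
\begin{enumerate}
\item[(a)] Let $A\trianglelefteq G$ be an abelian $p$-subgroup that is complemented in a Sylow $p$-subgroup. Then $G_\mu$ is visible over $AZ$ for every $\mu\in\Irr(A)$. If $G$ permutes the summands of a subgroup $\bigoplus_{\omega\in\Omega}W_\omega$ of $\Irr(A)$, all of them nontrivial, then $\Omega$ is visible over $AZ$.
\item[(b)] Let $N/Z$ be a nonabelian minimal normal subgroup of $G/Z$ of order divisible by $p$. Then the set of simple factors of $N/Z$ is visible over $N$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Every $p$-subgroup containing $A$ splits over $A$, so we can take $\theta=\mu\times\lambda$. The number of elements with support $\Sigma$ is $\prod_{\omega\in\Sigma}(|W_\omega|-1)$, which is prime to $p$. So a Sylow $p$-subgroup of $G_\Sigma$ fixes one of them, say $\mu$. Clearly $G_\mu\le G_\Sigma$.

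(b) Write $N=ZL_1\cdots L_t$ with components $L_i$, and let $\lambda_i$ be the restriction of $\lambda$ to $\bZ(L_i)=Z\cap L_i$. We identify $\Irr(N|\lambda)$ with $\prod_i\Irr(L_i|\lambda_i)$. The group $T=\bN_G(L_1)$ has an irreducible character of $p'$-degree over $\lambda$. Hence it has an orbit of $p'$-length on the characters of $p'$-degree in $\Irr(L_1|\lambda_1)$. Since
\[
\sum_{\varphi\in\Irr(L_1|\lambda_1)}\varphi(1)^2=|L_1:\bZ(L_1)|\equiv0\pmod p,
\]
there is a second such orbit. Conjugation transports these two orbits to each $L_i$, independently of the conjugating element.

Given $\Sigma$, consider the products whose factors lie in the first orbit on $\Sigma$, and in the second orbit outside $\Sigma$. Their number is prime to $p$, so a Sylow $p$-subgroup $P$ of $G_\Sigma$ fixes one of them, say $\theta$. Clearly $G_\theta\le G_\Sigma$. Both $\theta(1)$ and $|N:N'|$ are prime to $p$, so $\theta$ extends to $NP$ by \cite[Cor.~6.28]{isa}.
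\end{proof}

\begin{lem}\label{sets}
Let $X$ act transitively on $\Omega$, let $P$ be a Sylow $p$-subgroup of $X$, and let $k=v(|\Omega|)$. For $0\le i\le k$, there is a subset $\Delta_i$ of size $p^i$ with
\[
v(|X:X_{\Delta_i}|)=v(|P:P_{\Delta_i}|)=k-i.
\]
In particular, $v(|\Omega|)<n$ for every transitive visible $G$-set $\Omega$.
\end{lem}

\begin{proof}
A shortest $P$-orbit has length $p^k$. Let $\Delta_i$ be a block of size $p^i$ for $P$ on this orbit, so that $|P:P_{\Delta_i}|=p^{k-i}$. The $X$-translates of $\Delta_i$ cover the points of $\Omega$ equally often, so their number is divisible by $p^{k-i}$. The last statement follows from \eqref{shift}.
\end{proof}

\begin{lem}\label{alt}
There is a constant $c_2$ such that, if $G/Z$ is a subgroup of $\Sym(p^j)$ containing a Sylow $p$-subgroup of $\Alt(p^j)$, then $j\le c_2n$.
\end{lem}

\begin{proof}
We may assume that $j\ge3$, so that $X=G/Z$ is transitive. Let $\Gamma$ be a minimal block of size $p^i>1$, possibly the whole set, and put $t=p^{j-i}$. Then $X\le\Sym(\Gamma)\wr\Sym(t)$, and $X$ contains a Sylow $p$-subgroup of the group of even permutations in this wreath product.

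Suppose that $|\Gamma|=2$. A Sylow $2$-subgroup of $X$ is then a Sylow subgroup of the wreath product or of its even part. So it splits over $A=X\cap\Sym(2)^t$, which contains all the elements of even weight. A set $\Sigma$ of fewer than $t/2$ blocks defines a character of $A$ with stabilizer $X_\Sigma$. Lemmas \ref{vis}(a) and \ref{sets}, with \eqref{shift}, give $j-2\le n$.

Suppose that $|\Gamma|>2$. Then $X\cap\Alt(\Gamma)$ contains a Sylow $p$-subgroup of $\Alt(\Gamma)$, and it is a nontrivial normal subgroup of the primitive group $Y$ induced by $X_\Gamma$ on $\Gamma$. Let $S$ be a minimal normal subgroup of $Y$ inside it. The direct product $S^t$ of the conjugates of $S$ is normal in $X$, and $p$ divides $|S|$.

If $S$ is abelian, then $S^t$ is complemented in $Y\wr\Sym(t)$, and hence in $X$. If $S$ is nonabelian, then $S^t$ is a minimal normal subgroup of $X$, and $t$ divides the number of its simple factors. In both cases, Lemmas \ref{vis} and \ref{sets} give $j-i<n$.

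Finally, $Y$ contains a $p$-cycle if $p$ is odd, and a double transposition if $p=2$. If $i\ge4$, then $S=\Alt(\Gamma)$ by Jordan's theorems \cite[Sec.~3.3]{dm}. So $i-1\le\dl_p(S)\le c_1n$ by Lemma \ref{layer}(b).
\end{proof}

We write $G^\Omega$ for the permutation group induced by $G$ on $\Omega$.

\begin{pro}\label{perm}
There is a constant $c_3$ such that, if $\Omega$ is a transitive $G$-set that is visible over $N$, then either
\[
\dl_p(G^\Omega)\le c_3n\qquad\text{or}\qquad\dl_p(G/N)\le F_n+c_3n.
\]
\end{pro}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $G$. Choose a $P$-orbit $\Delta$ with $\dl(P^\Delta)=\dl(P^\Omega)$. Let $\Gamma$ be maximal among the $G$-blocks contained in $\Delta$, singletons included, and write $|\Gamma|=p^e$. Every non-empty $\Sigma\subseteq\Gamma$ has $G_\Sigma\le G_\Gamma$. So Lemma \ref{sets}, applied to $G_\Gamma$ on $\Gamma$, together with \eqref{shift} gives $e<n$. If $\Gamma=\Omega$, we are done.

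Otherwise, let $\Gamma'$ be a minimal $G$-block properly containing $\Gamma$. Then $\Gamma'\not\subseteq\Delta$. Let $\Delta'$ be the set of $P$-translates of $\Gamma'$, and write $|\Delta'|=p^k$. Apply Lemma \ref{sets} to $G_{\Delta'}\ge P$ acting on $\Delta'$, to get subsets $\Delta'_i\subseteq\Delta'$. Let $\Sigma_i$ be the union of $\Delta$ and the members of $\Delta'_i$.

The translates of $\Gamma'$ that meet $\Sigma_i$ are the members of $\Delta'$. Those contained in $\Sigma_i$ are the members of $\Delta'_i$. Hence
\[
P_{\Delta'_i}\le G_{\Sigma_i}\le G_{\Delta'}\cap G_{\Delta'_i},
\]
and so $v(|G:G_{\Sigma_i}|)=k-i$. By \eqref{shift}, $k<n$.

Let $Y=G_{\Gamma'}/C$ be the primitive group induced on the $m$ translates of $\Gamma$ in $\Gamma'$. The two block systems embed $P^\Delta$ in a wreath product of three $p$-groups, and we obtain
\begin{equation}\label{piece}
\dl_p(G^\Omega)\le e+\dl_p(Y)+k\le\dl_p(Y)+2n.
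\end{equation}
We may therefore assume that $m>32$ and that $p$ divides $|Y|$.

Suppose that $Y\ge\Alt(m)$, and let $j=\lfloor\log_pm\rfloor\ge\dl_p(Y)$. Let $\Sigma$ be the union of $p^j$ translates of $\Gamma$ in $\Gamma'$. The group $G_\Sigma$ is visible, and it induces at least $\Alt(p^j)$ on these translates. Lemmas \ref{gain}(a) and \ref{alt} give $j\le c_2n$. So the first alternative holds.

In the remaining case, we use Seress's theorem \cite{ser}: a primitive group of degree $m>32$ that does not contain $\Alt(m)$ has a regular orbit on subsets. Thus $C=G_\Sigma$ for some $\Sigma\subseteq\Gamma'$. So both $G_{\Gamma'}$ and $C$ are visible, and $v(|G:C|)\in\cH$. By Lemma \ref{gain}(b), we have $\dl_p(Y)\le f(a)+c_1n$, where $1\le a<n$ and exactly $a$ elements of $\cH$ are smaller than $v(|G:C|)$. Applying \eqref{shift} to $C$ gives $\dl_p(C/N)\le f(n-a)$. Since $C$ contains the kernel of the action on $\Omega$, \eqref{piece} yields
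\[
\dl_p(G/N)\le f(a)+f(n-a)+(c_1+2)n\le F_n+(c_1+2)n.\qedhere
\]
\end{proof}

\section{Proof of the main results}

We need one fact about primitive linear groups. It comes from the usual method of counting fixed vectors.

\begin{lem}\label{lin}
There is a constant $c_4$ with the following property. Let $T$ act irreducibly and primitively on a finite $\FF_p$-space $W$, with image $\bar T\le\GL(W)$. Put $d_0=\dl_p(\bar T/\bF^*(\bar T))$. If $d_0>c_4$, then there is a nonzero subspace $W_0$ such that, with $U=\bN_T(W_0)$ and $C=\bC_T(W_0)$:
\begin{enumerate}
\item[(a)] $|T:U|$ is prime to $p$, and $T_w\le U$ for every nonzero $w\in W_0$;
\item[(b)] $\dl_p(U/C)\ge d_0-4>0$;
\item[(c)] $|T_w:C|$ is prime to $p$ for some nonzero $w\in W_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Normal subgroups of $\bar T$ act homogeneously on $W$, and $\bO_p(\bar T)=1$. Let $Z_0$ be a maximal abelian normal subgroup of $\bar T$, and put $T_1=\bC_{\bar T}(Z_0)$. Then $Z_0$ is cyclic, so $\bar T/T_1$ is abelian. Every abelian normal subgroup of $\bar T$ inside $T_1$ lies in $Z_0$. Hence $\bF(T_1)$ has center $Z_0$ and class at most $2$.

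We consider two kinds of normal subgroups $R$ of $\bar T$.
\begin{enumerate}
\item[(i)] $R$ is a nonabelian Sylow subgroup of $\bF(T_1)$. Let $X_R$ be the group induced by $\bar T$ on $R/\bZ(R)$.
\item[(ii)] $R$ is the product of a $\bar T$-orbit of components. Let $X_R$ be the group induced by $\bar T$ on this orbit.
\end{enumerate}
In case (i), an automorphism that centralizes $\bZ(R)$ and $R/\bZ(R)$ is inner, because $|\operatorname{Hom}(R/\bZ(R),\bZ(R))|\le|R:\bZ(R)|$. So an element of $T_1$ lies in $\bF^*(T_1)$ if it has trivial image in every $X_R$ and induces an inner automorphism on every component. It follows that $\dl_p(X_R)\ge d_0-4$ for some $R$, which we now fix.

The irreducible $R$-submodules of $W$ form a projective space over a field of characteristic $p$. So a Sylow $p$-subgroup of $T$ fixes one of them, say $W_0$. Every nonzero vector of $W_0$ generates it as an $R$-module, and (a) follows. Since $R$ is faithful on $W_0$, the group $C$ centralizes $R$. This gives (b).

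Let $Y=U/C$, let $\FF=\operatorname{End}_R(W_0)$, and let $d=\dim_\FF W_0$. Then $Y$ acts $\FF$-semilinearly, and $|Y|\le|\FF||\Aut(R)|$. Let $x\in Y$ have order $p$. If $x$ is not $\FF$-linear, then it fixes at most $|\FF|^{d/2}$ vectors. If $x$ is linear, then it centralizes $\bZ(R)$. It is not a scalar, so it does not centralize $R$. For $y\in R$, the codimension of the fixed space of $x$ is then at least half that of $[x,y]$.

In case (i), we have $|R:\bZ(R)|=d^2$. Therefore
\[
\log_{|\FF|}|Y|\le2+2\log_2d+4(\log_2d)^2.
\]
For linear $x$, some $[x,y]$ is non-central in $R$, by coprime action. This commutator is conjugate to a nontrivial scalar multiple of itself, so its fixed space has dimension at most $d/2$. Thus every $x$ of order $p$ fixes at most $|\FF|^{-d/4}|W_0|$ vectors. These fixed spaces do not cover $W_0$ once $d$ exceeds an absolute constant.

In case (ii), let $t$ be the number of components of $R$. Then $W_0$ is a tensor product over $\FF$ of $t$ modules, one for each component. They have the same dimension $e\ge2$, since $W$ is homogeneous for $R$. Each component is a $2$-generated subgroup of $\GL_e(\FF)$, so
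\[
\log_{|\FF|}|Y|\le1+2e^2t+t\log_2t.
\]
For linear $x$, choose $y$ in a component with $[x,y]\ne1$. This commutator acts on at most two tensor factors, so its fixed space has codimension at least $e^{t-2}$. Thus every $x$ of order $p$ fixes at most $|\FF|^{-e^{t-2}/2}|W_0|$ vectors. These fixed spaces do not cover $W_0$ once $t$ exceeds an absolute constant.

Since $|X_R|$ is bounded in terms of $d$ in case (i), and in terms of $t$ in case (ii), part (c) holds if $c_4$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We show that $f(n)\le F_n+c_5n$ for an absolute constant $c_5$. This gives $f(n)\le c_5n^2$ by induction. Indeed, $F_1=0$, and for $n\ge2$ the inductive hypothesis gives $F_n\le c_5((n-1)^2+1)\le c_5(n^2-n)$.

By Lemma \ref{red}(c), it suffices to show that $\dl_p(G)\le F_n+cn$ for a central triple $(G,Z,\lambda)$ with $Z=\bO_{p'}(G)$ and $|\cH(G|\lambda)|\le n$. Write $\bar G=G/Z$ and $\cH=\cH(G|\lambda)$.

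\medskip
\emph{Step 1: We may assume that $\Phi(\bar G)=1$.}
\medskip

Since $\bO_{p'}(\bar G)=1$, the group $\Phi(\bar G)$ is the image of a normal $p$-subgroup $R$ of $G$. We have $\dl(R)\le n$ by Lemma \ref{layer}(a). Also $\bO_{p'}(\bar G/\Phi(\bar G))=1$, by the Schur--Zassenhaus theorem and the Frattini argument. So we may replace $G$ by $G/R$.

Now $A=\bO_p(G)$ is elementary abelian, completely reducible and complemented in $G$, by Gasch\"utz's theorems. Moreover, $\bE(\bar G)$ is a direct product of nonabelian minimal normal subgroups of order divisible by $p$. The only elements of $G$ that centralize both $A$ and $\bE(\bar G)$ are those of $AZ$.

Write $\Irr(A)$ as a direct sum of irreducible modules. Decompose each summand $V$ as $\bigoplus_{\omega\in\Omega_V}W_\omega$, where $G$ is transitive on $\Omega_V$ and $G_\omega$ is primitive on $W_\omega$. Let $\bar T_\omega$ be the image of $G_\omega$ in $\GL(W_\omega)$. For a nonabelian minimal normal subgroup $N/Z$ of $\bar G$, let $\Omega_N$ be its set of simple factors.

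\medskip
\emph{Step 2: We may assume that $\dl_p(G^\Omega)\le c_3n$ for each of the sets $\Omega=\Omega_V$ and $\Omega=\Omega_N$.}
\medskip

By Lemma \ref{vis}, these sets are visible over $AZ$ and over $N$, respectively. By Lemma \ref{layer}, both $\dl_p(AZ)$ and $\dl_p(N)$ are at most $c_1n$. So we are done if the second alternative of Proposition \ref{perm} ever holds.

\medskip
\emph{Step 3: We have $\dl_p(\bar T_\omega/\bF^*(\bar T_\omega))\le F_n+cn$ for every $\omega$.}
\medskip

We may assume that Lemma \ref{lin} applies to $T=G_\omega$ and $W=W_\omega$. For nonzero $w\in W_0$, we have $G_w=T_w\le U$. A Sylow $p$-subgroup of $U$ fixes such a vector, so $U$ is visible over $AZ$ by Lemma \ref{vis}(a). If instead we choose $w$ as in Lemma \ref{lin}(c), we see that $v(|G:C|)=v(|G:G_w|)\in\cH$. So $a<n$ in Lemma \ref{gain}(b), and $\dl_p(U/C)\le F_n+c_1n$. Now use Lemma \ref{lin}(b).

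\medskip
\emph{Step 4: Conclusion.}
\medskip

Let $K_V$ be the normal subgroup of elements of $G$ that stabilize every $W_\omega$ with $\omega\in\Omega_V$ and induce on it an element of $\bF^*(\bar T_\omega)$. By Steps 2 and 3, $\dl_p(G/K_V)\le F_n+cn$. Let $K_N=\bC_G(N/Z)$. By Step 2 and Lemma \ref{layer}(b), $\dl_p(G/K_N)\le c_1n+3+c_3n$. Let $K$ be the intersection of all the $K_V$ and $K_N$. Then $G/K$ embeds in the direct product of these quotients, so $\dl_p(G/K)\le F_n+cn$.

The group $K/AZ$ acts faithfully on $\Irr(A)$. It is therefore a subdirect product of normal subgroups of the groups $\bF^*(\bar T_\omega)$. So it is quasinilpotent \cite[X.13.3]{hb}, and $\bO_p(K/AZ)=1$. Its Sylow $p$-subgroups then lie in the central product of its components, which are components of $G/AZ$. Applying Lemma \ref{layer}(b) to $G/A$, we get $\dl_p(K/AZ)\le c_1n$. Since $A$ is abelian, $\dl_p(G)\le F_n+cn$.
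\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $n=|\hgt(B)|$. Among the blocks with defect group isomorphic to $D$ and the same set of heights, choose $B$, a block of $G$, with $|G:\bO_{p'}(\bZ(G))|$ minimal. By the Fong--Reynolds theorem, every block of a normal subgroup covered by $B$ is $G$-invariant.

Suppose that $B$ covers a nilpotent block of a normal subgroup $N\ge\bO_{p'}(\bZ(G))$. By K\"ulshammer and Puig \cite{kp}, $B$ is Morita equivalent over $\cO$ to a block, with defect group isomorphic to $D$, of a central $p'$-extension of a group of order $|G:N||D\cap N|$. Such an equivalence preserves heights. So $N/\bO_{p'}(\bZ(G))$ is a $p$-group, by minimality. In particular, $\bO_{p'}(G)$ is central. Moreover, $D\cap L\not\le\bZ(L)$ for every component $L$, since blocks with central defect groups are nilpotent.

Put $E=\bE(G)$, and let
\[
K_1=\bC_G(\bO_p(G)),\qquad K_2=E\,\bC_G(D\cap E).
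\]
Both are normal in $G$, the second by the Frattini argument. Let $K\in\{K_1,K_2\}$, and let $b$ be the block of $K$ covered by $B$. We claim that $B$ is the only block covering $b$. For $K_1$, this holds because the block idempotents of $G$ are supported on $K_1$. For $K_2$, it holds because $b$ has defect group $D\cap K_2$ and $\bC_G(D\cap K_2)\le K_2$ (see \cite[Thm.~9.19 and Lem.~9.20]{nav}). By \cite[Thm.~9.17]{nav}, it follows that $DK/K$ is a Sylow $p$-subgroup of $G/K$.

Let $\chi\in\Irr(B)$ have height zero, and let $\theta\in\Irr(b)$ lie under $\chi$. Then
\[
v(\chi(1))=v(|G:D|)=v(|K:D\cap K|)\le v(\theta(1)).
\]
So $(G,K,\theta)$ is admissible. Since $\Irr(G|\theta)\subseteq\Irr(B)$, we get $\dl(DK/K)\le f(n)$. Hence $\dl(D/D_1)\le f(n)$, where $D_1=D\cap K_1\cap K_2$.

The group $D_1$ centralizes $\bF(G)$. It normalizes every component $L$, because $\bC_G(D\cap E)$ centralizes a non-central element of $L$. Let $D_2$ be the kernel of the map $D_1\to\prod_L\Out(L)$, so that $\dl(D_1/D_2)\le3$. Then $D_2\le E\,\bC_G(\bF^*(G))=E\,\bZ(\bF(G))$, and so $D_2\le(D\cap E)\bZ(\bO_p(G))$. By Theorem \ref{comp}, $\dl(D_2)\le c_1n$. Altogether,
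\[
\dl(D)\le c_5n^2+3+c_1n,
\]
and we may take $\kappa=c_5+c_1+3$.
\end{proof}

Corollary \ref{B} follows by taking $B$ to be the principal block.

\section{Further directions}

It would be interesting to replace $n^2$ by a linear function of $n$ in Theorems \ref{A} and \ref{C}, as in Taketa's theorem. There should also be a counterpart of Theorem \ref{A} for the normality criterion of \cite{ms}, which says that $P=\bO_p(G)$ in the case $n=1$ of the following statement.

\begin{con}
Let $P$ be a Sylow $p$-subgroup of $G$. Suppose that, for every prime $q\ne p$, the character degrees in the principal $q$-block of $G$ have at most $n$ distinct $p$-parts. Then $\dl(P/\bO_p(G))$ is bounded in terms of $n$.
\end{con}

Theorem \ref{C} settles the $p$-solvable case.

\begin{pro}
In this situation, if $G$ is $p$-solvable, then $\dl(P/\bO_p(G))\le\kappa n^2+3$.
\end{pro}

\begin{proof}
The hypothesis passes to quotients, so we may assume that $\bO_p(G)=1$. Then $\bF^*(G)$ is a $p'$-group. Let $q\ne p$, let $Q$ be a Sylow $q$-subgroup of $E=\bE(G)$, and let $K$ be $\bC_G(\bO_q(G))$ or $E\,\bC_G(Q)$. As in the proof of Theorem \ref{A}, only the principal $q$-block of $G$ covers that of $K$. So it contains $\Irr(G/K)$, and $\dl_p(G/K)\le\kappa n^2$ by Theorem \ref{C}.

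The intersection $K_0$ of all these subgroups $K$ centralizes $\bF(G)$ and normalizes every component. Hence $K_0/(K_0\cap\bF^*(G))$ has derived length at most $3$, and the result follows.
\end{proof}

\end{document}
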